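\documentclass[11pt]{amsart}
\usepackage[hmarginratio={1:1},vmarginratio={1:1},textwidth=420pt]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\bc}{\mathbf c}
\newcommand{\bk}{\mathbf k}
\newcommand{\Tr}{\operatorname{Tr}}

\title[Spectral radius of heavy tailed matrices]{The spectral radius of sparse, heavy tailed random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the moduli of the outermost eigenvalues of an $n\times n$ non-Hermitian matrix whose entries are i.i.d.\ with tail $t^{-\alpha}$, $0<\alpha<2$, and are kept with probability $n^{\mu-1}$, $0<\mu\le1$. In the dense case the spectral radius is asymptotic to $(n\log n)^{1/\alpha}$. In general, the eigenvalue of rank $n^b$, $0\le b<1$, has modulus asymptotic to $(\kappa n^\mu\log n)^{1/\alpha}$, where $1/\kappa$ is the first root of an explicit polynomial depending on $\mu$ and $b$. The extreme eigenvectors are localized. The spectral radius is governed by the heaviest cycles of the matrix, and is far smaller than its largest entry.
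\end{abstract}
\maketitle

\section{Introduction}

This paper determines the size of the outermost eigenvalues of a square matrix whose entries are independent, possibly sparse, and of infinite variance. Fix $0<\alpha<2$ and a complex random variable $x$ such that, as $t\to\infty$,
\begin{gather}
\Pro(|x|>t)\sim t^{-\alpha},\label{tail}\\
\E[x\one_{\{|x|\le t\}}]=O(t^{1-\alpha}).\label{center}
\end{gather}
Condition \eqref{center} is a centering. It follows from \eqref{tail} when $\alpha<1$, it is equivalent to $\E x=0$ when $\alpha>1$, and for $\alpha=1$ it holds whenever $x$ is symmetric.

Fix also $0<\mu\le1$. Let $M=M_n=[m_{ij}]_{i,j=1}^n$ have independent entries, each of which is a copy of $x$ with probability $n^{\mu-1}$ and is zero otherwise. No symmetry is imposed on $M$. We order its eigenvalues so that $|\lambda_1(M)|\ge\dots\ge|\lambda_n(M)|$, and write $\rho(M)=|\lambda_1(M)|$ for the spectral radius.

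The top singular values of $M$ are well understood. Soshnikov \cite{Sos} discovered that the largest eigenvalues of a heavy tailed Hermitian matrix follow its largest entries. This principle was carried over to sample covariance matrices by Auffinger, Ben Arous and P\'ech\'e \cite{ABP}, to band matrices by Benaych-Georges and P\'ech\'e \cite{BP}, and to sparse rectangular matrices by Auffinger and Tang \cite{AT}. By \cite{AT}, the largest singular values of $M$ are of order $n^{(1+\mu)/\alpha}$ and have Poisson statistics.

The eigenvalues of $M$ behave differently, because one large entry off the diagonal does not create a large eigenvalue. For dense matrices with centered entries of variance one, Geman \cite{Gem} and Bai and Yin \cite{BY} showed that $\rho(M)\sim\sqrt n$ under extra moment assumptions. Bordenave, Caputo, Chafa\"\i\ and Tikhomirov \cite{BCCT} weakened these, and Bordenave, Chafa\"\i\ and Garc\'\i a-Zelada \cite{BCG} removed them. Sparse matrices with light tails are treated in \cite{BBK,Cos}.

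Much less is known when the variance is infinite. For $\mu=1$, and under mild regularity assumptions, Bordenave, Caputo and Chafa\"\i\ \cite{BCC} proved that the empirical spectral distribution of $n^{-1/\alpha}M$ converges to a law with unbounded support. This places $\rho(M)$ between the bulk scale $n^{1/\alpha}$ and the norm scale $n^{2/\alpha}$. We are not aware of an earlier result that identifies its order of magnitude.

We obtain the first order asymptotics of $\rho(M)$, and of every eigenvalue of rank at most $n^{1-\eps}$, for all $0<\alpha<2$ and $0<\mu\le1$. The law of $x$ need not be symmetric or have a density. The role of the largest entry in the Hermitian theory is taken over by the cycle $i_1\to\dots\to i_k\to i_1$ along which the entries have the largest geometric mean in modulus.

Several ingredients come from earlier work. Controlling eigenvalues through the second moment of $\det(1-zM)$ is the method of \cite{BCG}; see also \cite{BZ}. Rescaling a matrix by a potential, so that no entry exceeds the maximal cycle mean, is classical in max-plus algebra \cite{But}. Cycles with constrained partial sums were counted in \cite{MW,DSW} for the minimum mean-weight cycle problem. The rate $(n\log n)^{1/\alpha}$ is also that of a product of \emph{independent} stable matrices \cite{CN}, and is akin to the velocity of the exponential model in \cite{BDMM}. Here a single matrix is iterated, and two further arguments are needed. One shows that the entries stay independent after conditioning on the potential. The other shows that the rest of the matrix cannot cancel a heavy cycle.

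We write $L=\log n$, $[n]=\{1,\dots,n\}$ and $a^+=\max\{a,0\}$. An event holds \emph{with high probability} (w.h.p.) if its probability tends to one. The letters $c,C$ denote positive constants that may depend on all fixed parameters, but not on $n$. For a matrix $A$, we write $\|A\|$ for the operator norm, $s_{\min}(A)$ for the least singular value, and $\|A\|_\infty=\max_i\sum_j|a_{ij}|$. The average of $g$ over the circle $|z|=t$ is $\langle g\rangle_t$. Jensen's formula reads
\begin{equation}\label{jensen}
\Phi_A(r):=\sum_l\log^+\frac{|\lambda_l(A)|}{r}=\big\langle\log|\det(1-zA)|\big\rangle_{1/r}\ge0 .
\end{equation}
The variables $\omega_{ij}$ are independent, uniform on $[0,1]$, and independent of $M$.

Section \ref{sec2} contains the statements, Section \ref{sec3} the lemmas, and Section \ref{sec4} the proofs of the main theorems. Section \ref{sec5} treats the maximal cycle mean, for every $\alpha>0$.

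\section{Main results}\label{sec2}

For $\mu,w>0$, let $1/\kappa(\mu,w)$ be the smallest positive root of the polynomial
\begin{equation}\label{poly}
\theta\longmapsto 1+\sum_{j\ge1}\frac{(-\theta)^j}{j!}\big((w-(j-1)\mu)^+\big)^j .
\end{equation}
The root exists by Lemma \ref{lem:kappa}. For instance,
\[
\kappa(\mu,w)=w\quad(w\le\mu),\qquad
\kappa(\mu,w)=\frac{w+\sqrt{w^2-2(w-\mu)^2}}2\quad(\mu\le w\le2\mu).
\]

\begin{theorem}\label{thm:values}
Let $0<\alpha<2$ and $0<\mu\le1$, and assume \eqref{tail} and \eqref{center}. If $l=l_n$ satisfies $\log l/\log n\to b\in[0,1)$, then
\[
\frac{|\lambda_l(M_n)|^\alpha}{n^\mu\log n}\stackrel{P}{\longrightarrow}\kappa(\mu,1-b).
\]
In particular $\rho(M_n)^\alpha/(n^\mu\log n)\to\kappa(\mu,1)$ in probability, and for $\mu=1$,
\[
\frac{\rho(M_n)}{(n\log n)^{1/\alpha}}\stackrel{P}{\longrightarrow}1 .
\]
\end{theorem}

\begin{rem}
A matrix of independent standard Cauchy entries thus has spectral radius $(\frac2\pi+o(1))\,n\log n$, although its norm is of order $n^2$. Unlike the top singular values, the top eigenvalues have a deterministic size to leading order, and the first $n^{o(1)}$ of them have asymptotically the same modulus.
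\end{rem}

\begin{rem}
For $b\ge1-\mu$ the theorem gives $|\lambda_l|^\alpha\sim n^\mu\log(n/l)$. For smaller $b$ the formula changes, so sparsity affects the edge of the spectrum by more than a rescaling.
\end{rem}

\begin{rem}
Let $\mu=1$ and let $t^\alpha/\log n$ converge to a point of $(0,1)$. By the theorem, the proportion of eigenvalues of $n^{-1/\alpha}M$ outside the disc of radius $t$ is $\exp(-(1+o(1))t^\alpha)$. The tail asymptotics stated in \cite{BCC} for the limiting measure, where $n\to\infty$ is taken first, have $\frac\alpha2t^\alpha$ in the exponent. Extrapolating that formula does not give our constant, and we do not use it.
\end{rem}

The second theorem says that the extreme eigenvectors are carried by a small common set of coordinates.

\begin{theorem}\label{thm:vectors}
In the setting of Theorem \ref{thm:values}, suppose that $2b/(2-\alpha)<\beta<1$. There is $c>0$ such that, w.h.p., some set $V\subset[n]$ with $|V|\le n^\beta$ satisfies
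\[
\sum_{i\notin V}|v_i|^2\le n^{-c}
\]
for every unit vector $\mathbf v$ with $M_n\mathbf v=\lambda\mathbf v$ and $|\lambda|\ge|\lambda_l(M_n)|$.
\end{theorem}

For fixed $l$, any $\beta\in(0,1)$ is allowed. By transposition, the same statement holds for left eigenvectors.

\begin{rem}
We do not determine the fluctuations of $\rho(M)$. We also leave aside the borderline case $\alpha=2$, the case $\mu=0$, and tails with a nonconstant slowly varying factor.
\end{rem}

\section{Some useful lemmas}\label{sec3}

Only the tail condition \eqref{tail} is used in this section, and $\alpha$ may be any positive number.

\subsection{The constant $\kappa$.}

\begin{lem}\label{lem:kappa}
The number $\kappa=\kappa(\mu,w)$ is well defined, continuous in $(\mu,w)$, and strictly increasing in $w$. There is a Lipschitz function $f:[0,w]\to(0,\infty)$ with
\begin{equation}\label{eigen}
\int_{(s-\mu)^+}^wf(t)\,dt=\kappa f(s),\qquad 0\le s\le w .
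\end{equation}
\end{lem}

\begin{proof}
Let $f_\theta(s)=1+\sum_{j\ge1}(-\theta)^j((s-j\mu)^+)^j/j!$, so that \eqref{poly} is $f_\theta(w+\mu)$. We have $f_\theta=1$ on $[0,\mu]$ and $f_\theta'(s)=-\theta f_\theta(s-\mu)$ for $s>\mu$. In particular $f_\theta$ changes sign at its first zero.

Let $\theta$ be the least positive number for which $f_\theta$ has a zero in $[0,w+\mu]$. It exists, since $1/\min\{w,\mu\}$ has this property and small values do not. The first zero of $f_\theta$ must be $w+\mu$, for otherwise a slightly smaller $\theta$ would also qualify. Hence $\theta=1/\kappa$. Integrating the equation for $f_\theta$ from $\max\{s,\mu\}$ to $w+\mu$ gives \eqref{eigen} with $f=f_\theta$.

Since $f$ is bounded away from zero on $[0,w]$, the number $\kappa$ is the spectral radius of the positive operator in \eqref{eigen}. It is therefore nondecreasing in $\mu$ and in $w$. It is also homogeneous of degree one in $(\mu,w)$, and so it is continuous. Finally, for given $\mu$ the value of $\kappa$ determines $w+\mu$, as the first zero of $f_{1/\kappa}$. So the monotonicity in $w$ is strict.
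\end{proof}

\subsection{Results on heights.}\label{sec:heights}

Fix $w\in(0,1]$ and $\tau>\kappa(\mu,w)$, and put
\[
r=(\tau n^\mu L)^{1/\alpha},\qquad H=wL,\qquad
u_{ij}=\alpha\log\frac{|m_{ij}|}{r}+\frac{\omega_{ij}}L\in[-\infty,\infty).
\]
The term $\omega_{ij}/L$ only serves to break ties. By \eqref{tail}, and since $\E[|x|^\alpha\one_{\{|x|^\alpha\le t\}}]\sim\log t$,
\begin{gather}
\Pro(u_{ij}\ge u)\le\frac{Ce^{-u}}{nL}\qquad\text{for all }u\in\mathbb R,\label{utail}\\
n\,\E\big[e^{u_{ij}}\one_{\{u_{ij}\le vL\}}\big]=\frac{(\mu+v)^+}{\tau}+o(1)\qquad\text{uniformly in }|v|\le1.\label{umass}
\end{gather}

Given $\cE\subset[n]^2$, call $g:[n]\to[0,H]$ \emph{$\cE$-admissible} if
\[
g(i)\ge\min\{H,\,g(j)+u_{ij}\}\qquad\text{for all }(i,j)\in\cE .
\]
The constant $H$ is admissible, and so is any infimum of admissible functions. Thus there is a least one, $h_\cE$. We call $h=h_{[n]^2}$ the \emph{height}, and we set
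\[
S=\{i:h(i)=H\},\qquad \cA=\{(i,j):u_{ij}\ge h(i)-h(j)\}.
\]
Pairs in $\cA$ are called \emph{active}. If $i\notin S$, then $u_{ij}\le h(i)-h(j)$ for all $j$, so the active pairs in row $i$ are those with equality. Let $\cF$ be the $\sigma$-field generated by $\cA$ and the variables $(m_{ij},\omega_{ij})$, $(i,j)\in\cA$.

\begin{lem}\label{lem:cond}
\textup{(a)} The height is $\cF$-measurable. Given $\cF$, the variables $(m_{ij},\omega_{ij})$ with $(i,j)\notin\cA$ are independent, and each has its original law conditioned on $u_{ij}<h(i)-h(j)$.

\textup{(b)} Almost surely, each row $i\notin S$ contains at most one active pair.
\end{lem}

\begin{proof}
(a) We first show that $h=h_\cA$. Clearly $g:=h_\cA\le h$. Suppose that $h-g$ has a positive maximum, attained on the set $Z$. Let $(i,j)\in\cA$ with $i\in Z$. Since $g(i)<H$,
\[
g(i)\ge g(j)+u_{ij}\ge g(j)+h(i)-h(j).
\]
Hence $j\in Z$ and $u_{ij}=h(i)-h(j)$. For small $\delta>0$, the function $h-\delta\one_Z$ is therefore nonnegative and satisfies the constraints of all active pairs. It also satisfies those of the inactive pairs, which $h$ meets with room to spare. This contradicts the minimality of $h$.

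It follows that, for a deterministic set $\cE$, we have $\cA=\cE$ if and only if
\[
u_{ij}\ge h_\cE(i)-h_\cE(j)\ \text{ on }\cE,\qquad u_{ij}<h_\cE(i)-h_\cE(j)\ \text{ off }\cE,
\]
and that $h=h_\cE$ in this case. For the ``if'' part, note that the second condition makes $h_\cE$ admissible for all pairs. Since $h_\cE$ depends only on the variables indexed by $\cE$, part (a) follows from Fubini's theorem.

(b) The law of $u_{ij}$ has no atom in $\mathbb R$. So, almost surely, the sum of $u$ along a cycle is never zero. A vertex $v$ with $0<h(v)<H$ has an active pair in its row, because otherwise $h(v)$ could be lowered.

Suppose that $(i,j)$ and $(i,j')$ are distinct active pairs with $i\notin S$. Continue each along active pairs until a vertex of height $0$ or $H$ is reached. Along these walks $u$ equals the decrement of $h$, so both are self-avoiding and terminate. Their $u$-sums differ by $0$ or $\pm H$, and $u_{ij}$ occurs in only one of them. This has probability zero.
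\end{proof}

\begin{lem}\label{lem:size}
With high probability, $\sum_je^{h(j)}\le n\sqrt L$ and $|S|\le n^{1-w}/\sqrt L$. In particular, $S$ is empty w.h.p.\ when $w=1$.
\end{lem}

\begin{proof}
Take $f$ from Lemma \ref{lem:kappa} and $\vartheta\in(\kappa(\mu,w)/\tau,1)$. For $s\in[0,H]$ put $s'=\min\{H,s+u_{12}\}$. For large $n$, uniformly in $s$,
\begin{equation}\label{onestep}
n\,\E\big[e^{s'}f(s'/L)\one_{\{s'>0\}}\big]\le\vartheta e^sf(s/L).
\end{equation}
Indeed, by \eqref{umass} and \eqref{eigen}, the event $0<s'<H$ contributes $e^s(\kappa f(s/L)/\tau+o(1))$. By \eqref{utail}, the event $s'=H$ contributes at most $Ce^s/L$.

A \emph{climbing path} of length $k\ge0$ is a sequence of distinct vertices $v_0,\dots,v_k$ for which the numbers
\[
s_0=0,\qquad s_t=\min\{H,\,s_{t-1}+u_{v_tv_{t-1}}\}
\]
satisfy $s_1,\dots,s_k>0$. Iterating \eqref{onestep} gives
\begin{equation}\label{climb}
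\E\sum_{\text{climbing paths of length }k}e^{s_k}\le Cn\vartheta^k .
\end{equation}
Say that such a path \emph{closes} if $s_k+u_{v_av_k}>s_a$ for some $0\le a\le k$. The pair $(v_a,v_k)$ is not used by the path. By \eqref{utail} and \eqref{climb}, the expected number of closing paths is at most $\sum_kC(k+1)\vartheta^k/L=O(1/L)$.

Let $g(j)$ be the largest value of $s_k$ over all climbing paths ending at $j$. If no path closes, then $g$ is admissible. To see this, take an optimal path to $j$ and any $i$ with $g(j)+u_{ij}>0$. If $i$ is not on the path, extend the path to $i$. If $i=v_a$, then $g(j)+u_{ij}\le s_a\le g(i)$. Hence $h\le g$ w.h.p.

By \eqref{climb}, $\E\sum_je^{g(j)}\le Cn$. Applying \eqref{utail} to the last step of a path also gives $\E\,\#\{j:g(j)=H\}\le Cne^{-H}/L$. Markov's inequality finishes the proof.
\end{proof}

\subsection{An upper bound on determinants.}

The next lemma extends the second moment computation of \cite{BCG}.

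\begin{lem}\label{lem:det}
Let $G$ be a deterministic $n\times n$ matrix with $\|G\|_\infty\le K$. Let $\Xi=[\xi_{ij}]$ have independent centered entries with $\E|\xi_{ij}|^2\le\sigma_j$. Then
\[
\E|\det(1-G\Xi)-1|^2\le\sum_{k\ge1}\Big(K^2\sum_j\sigma_j\Big)^k .
\]
\end{lem}

\begin{proof}
By the Cauchy--Binet formula,
\[
\det(1-G\Xi)-1=\sum_{k\ge1}(-1)^k\sum_{|I|=|J|=k}\det G_{JI}\,\det\Xi_{IJ}.
\]
Products of entries of $\Xi$ over distinct sets of positions are orthogonal. So the terms above are orthogonal, and $\E|\det\Xi_{IJ}|^2\le k!\prod_{j\in J}\sigma_j$. The rows of $G$ have Euclidean norm at most $K$, so the Cauchy--Binet formula and Hadamard's inequality give $\sum_I|\det G_{JI}|^2\le K^{2k}$. Finally, $k!\sum_{|J|=k}\prod_{j\in J}\sigma_j\le(\sum_j\sigma_j)^k$.
\end{proof}

\subsection{Smoothing the entries.}

Let $K_0=1+3/\alpha$. The event
\[
\Omega_0=\Big\{\max_{i,j}|m_{ij}|\le n^{3/\alpha}\Big\}
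\]
holds w.h.p., and on it $\|M\|\le n^{K_0}$. We need a crude bound on the least singular value. Its proof adapts standard arguments \cite{RV,TV,GT} to entries without a variance.

We use the Kolmogorov--Rogozin inequality \cite{Ess}. If $X_1,\dots,X_k$ are independent real variables with $\sup_a\Pro(|X_j-a|\le\delta)\le1-c$ for each $j$, then $\sup_a\Pro(|\sum_jX_j-a|\le\delta)\le C(ck)^{-1/2}$, where $C$ is absolute.

\begin{lem}\label{lem:lsv}
There is $C_1$ such that, for large $n$ and all $\lambda\in\mathbb C$ with $|\lambda|\le n^{K_0}$,
\[
\Pro\big(\Omega_0\cap\{s_{\min}(M-\lambda)\le n^{-C_1}\}\big)\le n^{-\mu/4}.
\]
\end{lem}

\begin{proof}
Put $A=M-\lambda$ and $p=n^{\mu-1}$. Call $v\in\mathbb C^n$ \emph{$(k,\delta)$-spread} if at least $k$ of its coordinates have modulus at least $\delta$. For such a deterministic $v$ and any row $A_i$,
\begin{equation}\label{smallball}
\Pro(|A_iv|\le c\delta)\le\min\big\{e^{-c\min\{1,kp\}},\,C(kp)^{-1/2}\big\}.
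\end{equation}
To see this, condition on which entries of the row are kept. Since $x$ is not constant, one kept entry among the large coordinates of $v$ already bounds the probability by $1-c$. This gives the first bound. Except with probability $e^{-kp/8}$, at least $kp/2$ of these entries are kept. The second bound then follows from the Kolmogorov--Rogozin inequality, applied to the real or to the imaginary parts, whichever meet its hypothesis for at least half of those entries.

Define $k_*=n^{1-\mu/8}$, $k_0=1$, $\delta_0=n^{-1/2}$, and
\[
k_{j+1}=\min\{k_jn^{\mu/2},k_*\},\qquad\delta_{j+1}=\delta_jn^{-K_0-2}.
\]
Fix $J$ with $k_J=k_*$, and put $\delta=\delta_J$. Let $A'$ be either $A^{\mathsf T}$ or $A$ with one row deleted. We claim that on $\Omega_0$, except with probability $Ce^{-cn^\mu}$, every unit vector $v$ with $\|A'v\|_2<\delta$ is $(k_*,\delta)$-spread.

Every unit vector is $(k_0,\delta_0)$-spread. So if $v$ is not $(k_*,\delta)$-spread, then for some $j<J$ it is $(k_j,\delta_j)$-spread but not $(k_{j+1},\delta_{j+1})$-spread. Replace its coordinates of modulus less than $\delta_{j+1}$ by zero, and round the others to $\delta_{j+1}\mathbb Z[i]$. The result $v'$ is $(k_j,\delta_j/2)$-spread and takes at most $n^{Ck_{j+1}}$ values. On $\Omega_0$ we have $\|A'(v-v')\|_2=o(\delta_j)$. By \eqref{smallball} and the independence of the rows, each fixed $v'$ satisfies
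\[
\Pro(\|A'v'\|_2\le c\delta_j)\le\exp\big(-c\min\{n,k_jn^\mu\}\big).
\]
A union bound proves the claim.

For each $i$, choose a unit vector $v^{(i)}$ annihilated by the rows other than $A_i$, as a function of those rows. Suppose that $\Omega_0$ and the claim hold for all $A'$, and that $s_{\min}(A)\le\delta^3$. Take a unit vector $u$ with $\|A^{\mathsf T}u\|_2\le\delta^3$. Then $u$ and all the $v^{(i)}$ are $(k_*,\delta)$-spread. Since $u^{\mathsf T}Av^{(i)}=u_iA_iv^{(i)}$, there are at least $k_*$ indices $i$ for which $v^{(i)}$ is spread and $|A_iv^{(i)}|\le\delta^2$. By \eqref{smallball} and Markov's inequality, this has probability at most $C(n/k_*)(k_*p)^{-1/2}=Cn^{-5\mu/16}$.
\end{proof}

Put $C_2=C_1+K_0+2$, and define the smoothed matrix $M'=[m'_{ij}]$ by
\[
m'_{ij}=m_{ij}\,(1+n^{-C_2}\omega_{ij}).
\]
On $\Omega_0$ we have $\|M'-M\|\le n^{-C_1-2}$. The next lemma transfers lower bounds from $M'$ to $M$.

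\begin{lem}\label{lem:smooth}
Fix $\eps>0$, and let $r=r_n\in[e^\eps,n^{K_0}]$. With high probability,
\[
\Phi_{M'}(r)\le\Phi_M(e^{-\eps}r)+1 .
\]
\end{lem}

\begin{proof}
We work on $\Omega_0$. Put $r_0=e^{-\eps}r$ and $a_l=\lambda_l(M)/r_0$. Let $\phi_l(z)=1-a_lz$ if $|a_l|\le1$, and $\phi_l(z)=\bar a_l-z$ otherwise. In the open unit disc, $|\phi_l(z)|\ge\max\{|1-a_lz|,\,1-|z|\}$. Hence
\[
\psi(z)=\frac{\det(1-zM'/r_0)}{\prod_l\phi_l(z)}
\]
is analytic there. By \eqref{jensen} and the mean value property,
\[
\langle\log|\psi|\rangle_{e^{-\eps}}=\Phi_{M'}(r)-\Phi_M(r_0).
\]

Fix an integer $J>1+5/\mu$. For $1\le j\le J$, let $\gamma_j$ be the maximum of $\log^+|\psi|$ on the circle $|z|=e^{-j\eps/J}$. The bound $|\phi_l|\ge1-|z|$ gives $\gamma_1\le CnL$. At a point where $s_{\min}(M-r_0/z)>n^{-C_1}$, we have
\[
|\psi(z)|\le\left|\frac{\det(M'-r_0/z)}{\det(M-r_0/z)}\right|\le(1+n^{-2})^n .
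\]
By Lemma \ref{lem:lsv}, Fubini's theorem and Markov's inequality, w.h.p.\ such points fill all but a proportion $n^{-\mu/5}$ of each of the $J$ circles. As $\log^+|\psi|$ is subharmonic, the Poisson integral gives $\gamma_{j+1}\le C(n^{-1}+n^{-\mu/5}\gamma_j)$. Therefore $\gamma_J=o(1)$, which proves the lemma.
\end{proof}

\subsection{Results on heavy cycles.}\label{sec:cycles}

Fix $b\in(0,1)$ and $0<\eps<\min\{\mu,1-b\}$. In this subsection,
\begin{gather*}
\kappa_\eps=\kappa(\mu-\eps,1-b-\eps),\qquad r=(e^{-\eps}\kappa_\eps n^\mu L)^{1/\alpha},\qquad T=\lceil L^3\rceil,\qquad q=\lceil n^b/L^5\rceil,\\
k_+=\lfloor(1-b-\eps)L/\eps\rfloor,\qquad k_-=\lfloor(\mu-\eps)L/\eps\rfloor .
\end{gather*}
Let $Q$ be the matrix indexed by the \emph{levels} $0,\dots,k_+$ with $Q(k,k')=\one_{\{k'-k\ge-k_-\}}$, and let $\Lambda$ be its Perron eigenvalue.

Apply $Q$ to the positive vector $f(\eps k/L)$, where $f$ is the eigenfunction \eqref{eigen} for $\kappa_\eps$. Comparing Riemann sums with integrals gives $\Lambda\sim\kappa_\eps L/\eps$. For a large fixed $t_0$, every entry of $Q^{t_0}$ is of order $L^{t_0-1}$, since the intermediate levels can be chosen freely within distance $cL$ of the linear interpolation. So the left and right Perron vectors can be normalized to have entries in $[1,C]$, and the row sums of $Q^t$ are of order $\Lambda^t$, uniformly in $t$. Writing $Q^T=Q^{t_0}Q^{T-t_0}$, we obtain
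\begin{equation}\label{perron}
Q^t(k,k')\le C\Lambda^t\quad(t\ge1),\qquad c\Lambda^T\le\Tr Q^T\le C\Lambda^T .
\end{equation}

For integers $-k_-\le a\le k_+$, define the \emph{bands}
\[
\mathcal B_a=\{z\in\mathbb C:\ e^{\eps a}\le|z/r|^\alpha<e^{\eps(a+1)}\}.
\]
They lie in the annulus $n^c\le|z|\le n^C$. By \eqref{tail}, uniformly in $a$ and for large $n$,
\[
\Pro(m'_{ij}\in\mathcal B_a)=(1+o(1))\frac{(e^\eps-1)e^{-\eps a}}{\kappa_\eps nL}\ \ge\ p_a:=\frac{n^{b/T}e^{-\eps a}}{n\Lambda}.
\]
Independently for each entry, if $m'_{ij}\in\mathcal B_a$ we give the pair $(i,j)$ the \emph{label} $a$ with probability $p_a/\Pro(m'_{ij}\in\mathcal B_a)$. A pair then has label $a$ with probability exactly $p_a$. Given that label, $m'_{ij}$ has its law conditioned on $\mathcal B_a$, which we denote by $\Pro_a$.

A \emph{closed level sequence} is $\bk=(k_0,\dots,k_T)$ with $k_T=k_0$ and $Q(k_{t-1},k_t)=1$ for all $t$. A \emph{circuit} is such a sequence together with distinct vertices $v_1,\dots,v_T$, where we put $v_0=v_T$. It is \emph{present} if each edge $(v_{t-1},v_t)$ has label $k_t-k_{t-1}$. The labels along a circuit sum to zero. Hence
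\begin{equation}\label{present}
\Pro(\text{a given circuit is present})=n^b(n\Lambda)^{-T},
\end{equation}
and a present circuit satisfies $\prod_t|m'_{v_{t-1}v_t}|\ge r^T$.

\begin{lem}\label{lem:circuits}
With high probability, there are $q$ vertex-disjoint present circuits.
\end{lem}

\begin{proof}
Let $Z$ count the present circuits. By \eqref{perron} and \eqref{present}, $\E Z$ is of order $n^b$. At most $T(k_++1)=O(L^4)$ present circuits have any given edge set.

Condition on a circuit $\Gamma$ being present. We bound the expected number of present circuits that meet $\Gamma$ but have a different edge set. Such a circuit alternates between $j\ge1$ subpaths of $\Gamma$, possibly single vertices, and $j$ \emph{bridges}. A bridge has no edge and no interior vertex in $\Gamma$. The levels along a subpath are determined by the first of them. So there are at most $TL^{Cj}$ choices for the starting point, the subpaths, their levels, and the lengths of the bridges.

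Consider bridges with $t$ edges between given vertices, at given levels $k$ and $k'$. By \eqref{perron}, the expected number of those that are present is at most
\[
n^{t-1}Q^t(k,k')\Big(\frac{n^{b/T}}{n\Lambda}\Big)^te^{-\eps(k'-k)}\le Cn^{bt/T}\,n^{-b-\eps}.
\]
The bridges of one circuit use distinct edges and have total length at most $T$. The expectation in question is therefore at most
\[
Tn^b\sum_{j\ge1}\big(CL^Cn^{-b-\eps}\big)^j=o(1).
\]

Vertex-disjoint circuits are independent, so $\operatorname{Var}Z\le CL^4\,\E Z$, and $Z\ge cn^b$ w.h.p. Moreover, w.h.p.\ only $o(n^b)$ present circuits meet a present circuit with a different edge set. Discard these, and keep one circuit for each remaining edge set. This leaves at least $cn^b/L^4\ge q$ disjoint circuits.
\end{proof}

If the entries had uniform phases, Mahler's inequality \cite{Mah} would show that, in logarithmic mean, a polynomial is at least as large as its top monomial. The next lemma is a substitute, in which the randomness of the levels replaces that of the phases. Under $\E_\bk$, the variables $x_1,\dots,x_T$ are independent and $x_t$ has law $\Pro_{k_t-k_{t-1}}$.

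\begin{lem}\label{lem:cancel}
Let $P(x_1,\dots,x_T)$ be a polynomial of degree at most one in each variable, in which $x_1\cdots x_T$ has coefficient $P_*\ne0$. Then, uniformly in $P$,
\[
\sum_{\bk\text{ closed}}\E_\bk\left|\frac{P(x_1,\dots,x_T)}{P_*\,x_1\cdots x_T}\right|^{-1/L}\le CL\,\Lambda^Te^{o(T/L)} .
\]
\end{lem}

\begin{proof}
For $y\in\mathbb C$, put $\chi_a(y)=\E|1-y/X|^{-1/L}$, where $X$ has law $\Pro_a$. We first show that
\begin{equation}\label{chi}
\sup_y\sum_a(\chi_a(y)-1)^+=o(1).
\end{equation}
If $|X|\le|y|/2$ throughout the band, then $\chi_a(y)\le1$. If $|X|\ge2|y|$ throughout the band, then $|1-y/X|^{-1/L}\le1+2|y/X|/L$. These bands contribute $O(1/L)$ in total, by a geometric sum.

A bounded number of bands remain. For $t\le1/2$, the inequality $|1-y/X|\le t$ confines $\log|X|$ to an interval of length at most $4t$. Uniformly in $a$ and $y$, its probability is
\begin{itemize}
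\item at most $Ct+o(1)$ for each fixed $t$, by \eqref{tail};
\item at most $n^Ct$ for all $t$, because $\log(1+n^{-C_2}\omega_{ij})$ has a density bounded by $2n^{C_2}$ and each band has probability at least $n^{-C}$.
\end{itemize}
By the first bound, $(|1-y/X|^{-1/L}-1)^+$ tends to zero in probability. By the second, and since $n^{1/L}=e$, it is bounded in $L^2$. Hence $\chi_a(y)\le1+o(1)$, and \eqref{chi} follows.

Let $g$ be the left Perron vector of $Q$, with $1\le g\le C$. As $\Lambda$ is of order $L$, \eqref{chi} gives, for all $y$ and $k'$,
\begin{equation}\label{transfer}
\sum_kg(k)Q(k,k')\chi_{k'-k}(y)\le\Lambda g(k')\big(1+o(1/L)\big).
\end{equation}

Put $P_0=P$ and $P_t=\partial P_{t-1}/\partial x_t$. Then $P_t$ depends only on $x_{t+1},\dots,x_T$, and $P_T=P_*$. The laws $\Pro_a$ have no atoms, so almost surely every $P_t$ is nonzero. We can thus write $P_{t-1}=(x_t-y_t)P_t$, where $y_t$ is a function of $x_{t+1},\dots,x_T$. This gives
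\[
\frac{P}{P_*\,x_1\cdots x_T}=\prod_{t=1}^T\Big(1-\frac{y_t}{x_t}\Big).
\]
In the sum to be estimated, drop the constraint $k_0=k_T$ and insert the factor $g(k_0)\ge1$. Integrate over $x_1$ and sum over $k_0$, using \eqref{transfer}. Do the same with $x_2$ and $k_1$, and so on. The result is at most $\Lambda^T(1+o(1/L))^T\sum_{k_T}g(k_T)$, as required.
\end{proof}

\section{Proof of the main theorems}\label{sec4}

\subsection{Proof of Theorem \ref{thm:values}}

\subsubsection{Proof strategy}

Both bounds go through \eqref{jensen}. For the upper bound we conjugate $M$ by the heights. Outside $S$, each row then has at most one active entry, of modulus at most one, and the other entries form a small independent perturbation. For the lower bound we expand $\det(1-zM')$ in the entries of many disjoint heavy circuits. The top coefficient is again a characteristic polynomial, so its logarithmic mean is nonnegative, and Lemma \ref{lem:cancel} rules out cancellation.

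\subsubsection{The upper bound}\label{sec:upper}

We use the notation of Section \ref{sec:heights} and fix $\eps>0$. Put
\[
t_{ij}=re^{(h(i)-h(j))/\alpha},\qquad \tilde m_{ij}=m_{ij}/t_{ij}.
\]
The matrix $\tilde M=[\tilde m_{ij}]$ is conjugate to $M/r$ by $\operatorname{diag}(e^{h(i)/\alpha})$. Let $\Omega\in\cF$ be the event that the bounds of Lemma \ref{lem:size} hold and that $|m_{ij}|\le n^{3/\alpha}$ for all active pairs. It holds w.h.p., and we work on it.

By \eqref{tail}, \eqref{center} and $\alpha<2$, for all $t>0$,
\[
\big|\E[x\one_{\{|x|<t\}}]\big|\le Ct^{1-\alpha},\qquad\E[|x|^2\one_{\{|x|<t\}}]\le Ct^{2-\alpha}.
\]
By Lemma \ref{lem:cond}(a), an inactive entry is conditioned on $|m_{ij}|<t_{ij}e^{-\omega_{ij}/(\alpha L)}$. By \eqref{utail} and $H\le L$, this event has probability at least $1-C/L$. So for $(i,j)\notin\cA$,
\begin{equation}\label{moments}
\big|\E[\tilde m_{ij}\mid\cF]\big|+\E\big[|\tilde m_{ij}|^2\mid\cF\big]\le Cn^{\mu-1}t_{ij}^{-\alpha}\le\frac{Ce^{h(j)}}{nL}=:\sigma_j,
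\end{equation}
and $\sum_j\sigma_j\le C/\sqrt L$. By Lemma \ref{lem:cond}(b), a row outside $S$ has at most one active entry, and its modulus is at most one. The active entries of $\tilde M$ in the rows of $S$ have modulus at most $n^{4/\alpha}$.

Let $\tilde M_\zeta$ be $\tilde M$ with the rows in $S$ multiplied by $\zeta\in\mathbb C$. For $|\zeta|\le\zeta_0:=n^{-2-4/\alpha}$, write
\[
B=\E[\tilde M_\zeta\mid\cF],\qquad\Xi=\tilde M_\zeta-B .
\]
The preceding bounds give $\|B\|_\infty\le1+o(1)$. So for $|z|\le e^{-\eps}$ the matrix $G(z)=(1-zB)^{-1}$ exists, and $\|G(z)\|_\infty\le K:=2/(1-e^{-\eps})$. We have
\[
\det(1-z\tilde M_\zeta)=\det(1-zB)\,d(z),\qquad d(z)=\det(1-zG(z)\Xi).
\]
Given $\cF$, the entries of $\Xi$ are independent and centered. Lemma \ref{lem:det} and \eqref{moments} yield
\begin{equation}\label{dclose}
\E\big[|d(z)-1|^2\mid\cF\big]\le C/\sqrt L,\qquad|z|\le e^{-\eps}.
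\end{equation}

Let $\Psi$ be the average of $\log|\det(1-z\tilde M_\zeta)|$ over $|z|=e^{-\eps}$ and $|\zeta|=\zeta_0$. By \eqref{jensen}, $\Psi\ge0$, and the factor $\det(1-zB)$ contributes zero to $\Psi$. Since $\log|d|\le|d-1|$, \eqref{dclose} gives $\E[\Psi\mid\cF]=o(1)$.

For fixed $z$, the function $\zeta\mapsto\det(1-z\tilde M_\zeta)$ is a polynomial of degree at most $|S|$. Each of its roots $a$ satisfies $|1-a|\le(1+1/\zeta_0)\max\{\zeta_0,|a|\}$. Applying Jensen's formula in $\zeta$ and then averaging in $z$, we get
\[
\Phi_M(e^\eps r)\le|S|\log(1+1/\zeta_0)+\Psi\le CL|S|+\Psi .
\]
Every eigenvalue of modulus at least $e^{2\eps}r$ contributes at least $\eps$ to the left side. By Lemma \ref{lem:size}, w.h.p.\ there are at most $Ln^{1-w}$ such eigenvalues, and there are none if $w=1$.

If $b=0$, take $w=1$. If $b>0$, take $w$ slightly larger than $1-b$, so that $Ln^{1-w}<l$ for large $n$. In both cases $|\lambda_l|^\alpha\le e^{2\alpha\eps}\tau n^\mu L$ w.h.p. Since $\eps>0$ and $\tau>\kappa(\mu,w)$ are arbitrary and $\kappa$ is continuous, this is the upper bound.

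\subsubsection{The lower bound}

We now use the notation of Section \ref{sec:cycles}, for the moment with an arbitrary $b\in(0,1)$. Put $r_1=e^{-2\eps}r$.

Let $\bc$ be an ordered $q$-tuple of vertex-disjoint circuits. Let $W_\bc$ be the product of the $qT$ entries of $M'$ along them. Let $M'_\bc$ be $M'$ with the rows and columns of their vertices deleted. The polynomial $\det(1-zM')$ has degree at most one in each of those $qT$ entries, and the coefficient of their product is $\pm z^{qT}\det(1-zM'_\bc)$. For present $\bc$, define
\[
Y_\bc(z)=\frac{\det(1-zM')}{z^{qT}\,W_\bc\det(1-zM'_\bc)},\qquad y_\bc=\langle\log|Y_\bc|\rangle_{1/r_1}.
\]

Fix the vertices of $\bc$, all the entries off its edges, and a point $z\neq0$ with $\det(1-zM'_\bc)\ne0$. Only finitely many $z$ are excluded. By \eqref{present}, every choice of level sequences is present with the same probability $(n^b(n\Lambda)^{-T})^q$. Given its presence, the entries along the circuits have the laws in Lemma \ref{lem:cancel}.

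Apply that lemma to the first circuit, with the entries of the other circuits fixed. The top coefficient is a polynomial in those other entries, and is almost surely nonzero. Apply the lemma to this polynomial and the second circuit, and so on. There are at most $n^{qT}$ choices of the vertices, so
\[
\E\sum_{\bc\text{ present}}\big\langle|Y_\bc|^{-1/L}\big\rangle_{1/r_1}\le\big(CLn^be^{o(T/L)}\big)^q .
\]
By convexity, $e^{-y_\bc/L}\le\langle|Y_\bc|^{-1/L}\rangle_{1/r_1}$. Since $T/L\ge L^2$, it follows that
\[
\Pro\big(y_\bc\le-\eps qT\text{ for some present }\bc\big)\le\big(CLn^be^{-(\eps-o(1))T/L}\big)^q\longrightarrow0 .
\]

By Lemma \ref{lem:circuits}, w.h.p.\ some $\bc$ is present. It satisfies $|W_\bc|\ge r^{qT}$. Using \eqref{jensen} for $M'$ and for $M'_\bc$, we obtain, w.h.p.,
\[
\Phi_{M'}(r_1)=y_\bc+\log\frac{|W_\bc|}{r_1^{qT}}+\Phi_{M'_\bc}(r_1)\ge-\eps qT+2\eps qT=\eps qT .
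\]
Lemma \ref{lem:smooth} turns this into $\Phi_M(e^{-3\eps}r)\ge\eps qT-1$. On $\Omega_0$, each eigenvalue contributes at most $CL$ to $\Phi_M(e^{-3\eps}r)$. So w.h.p.\ at least $q\ge n^b/L^5$ eigenvalues of $M$ satisfy
\[
|\lambda|^\alpha>e^{-\eps-3\alpha\eps}\,\kappa(\mu-\eps,1-b-\eps)\,n^\mu L .
\]
Apply this with $b$ slightly larger than $\lim\log l/\log n$ and with $\eps$ small. The continuity of $\kappa$ gives the lower bound, and Theorem \ref{thm:values} is proved. \qed

\subsection{Proof of Theorem \ref{thm:vectors}}

Choose $b'>b$ and $\beta'$ with $2b'/(2-\alpha)<\beta'<\beta$, and put $w=1-b'$. Since $\kappa$ is strictly increasing in $w$, we can choose $\tau$ and $\eps>0$ with
\[
\kappa(\mu,w)<\tau<e^{-2\alpha\eps}\kappa(\mu,1-b).
\]
We use the notation of Section \ref{sec:upper} with $\zeta=0$, and work on $\Omega$. By Theorem \ref{thm:values}, $|\lambda_l|\ge e^{2\eps}r$ w.h.p.

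\subsubsection{The resolvent}

Let $R(z)=(1-z\tilde M_0)^{-1}$. The entries of $d(z)R(z)$ are analytic on $|z|\le e^{-\eps}$. Fix $i$, and add to the $i$-th column of $\Xi$ a vector of new independent variables $\xi_j$, uniform on $\{\pm1/(2K)\}$. This replaces $d(z)$ by
\[
d(z)\Big(1-z\sum_jR_{ij}(z)\xi_j\Big).
\]
Lemma \ref{lem:det} applies to the modified matrix, now with $K^2\sum_j\sigma_j\le1/4+o(1)$. Averaging over the $\xi_j$, we find
\[
\E\Big[\sum_j|d(z)R_{ij}(z)|^2\,\Big|\,\cF\Big]\le C,\qquad|z|=e^{-\eps}.
\]
By Cauchy's formula, the variables
\[
X_i=\sup_{|z|\le e^{-2\eps}}\sum_j|d(z)R_{ij}(z)|^2
\]
satisfy $\E[X_i\mid\cF]\le C$. In the same way, \eqref{dclose} shows that w.h.p.\ $|d(z)|\ge1/2$ for all $|z|\le e^{-2\eps}$.

\subsubsection{Eigenvectors}

Let $\mathbf v$ be a unit vector with $M\mathbf v=\lambda\mathbf v$ and $|\lambda|\ge e^{2\eps}r$. Put $z=r/\lambda$ and $\tilde v_j=e^{-h(j)/\alpha}v_j$. Then $\tilde{\mathbf v}=z\tilde M\tilde{\mathbf v}$. Hence $(1-z\tilde M_0)\tilde{\mathbf v}$ is the restriction of $\tilde{\mathbf v}$ to $S$, which has norm at most $e^{-H/\alpha}$. By the Cauchy--Schwarz inequality,
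\[
|v_i|^2\le4X_i\,e^{2(h(i)-H)/\alpha}\qquad\text{for all }i .
\]
The right side does not depend on $\mathbf v$.

Let $V=\{i:h(i)>(1-\beta')L\}$. Since $\sum_ie^{h(i)}\le n\sqrt L$ on $\Omega$, we have $|V|\le n^{\beta'}\sqrt L\le n^\beta$ for large $n$, and
\begin{align*}
\E\Big[\sum_{i\notin V}X_ie^{2(h(i)-H)/\alpha}\,\Big|\,\cF\Big]
&\le Cn^{-2w/\alpha}\,n^{(2/\alpha-1)(1-\beta')}\,n\sqrt L\\
&=C\sqrt L\;n^{(2b'-(2-\alpha)\beta')/\alpha}.
\end{align*}
The last exponent is negative, and Markov's inequality completes the proof. \qed

\section{Maximal cycle means}\label{sec5}

The lemmas of Section \ref{sec3} also determine the maximal cycle mean
\[
\rho_\circ(M)=\max_{k\ge1}\ \max_{i_1,\dots,i_k}\ |m_{i_1i_2}m_{i_2i_3}\cdots m_{i_ki_1}|^{1/k}.
\]
For this quantity neither centering nor the restriction $\alpha<2$ is needed.

\begin{theorem}\label{thm:cycle}
Let $\alpha>0$ and $0<\mu\le1$, and assume \eqref{tail}. Then
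\[
\frac{\rho_\circ(M_n)^\alpha}{n^\mu\log n}\stackrel{P}{\longrightarrow}\kappa(\mu,1).
\]
If in addition $\alpha<2$ and \eqref{center} holds, then $\rho(M_n)/\rho_\circ(M_n)\to1$ in probability.
\end{theorem}

\begin{proof}
Take $w=1$ in Section \ref{sec:heights}. By Lemma \ref{lem:size}, $S$ is empty w.h.p., and then $u_{ij}\le h(i)-h(j)$ for all $i,j$. Summing along a cycle gives $\rho_\circ(M)^\alpha\le\tau n^\mu L$, where $\tau>\kappa(\mu,1)$ is arbitrary.

By Lemma \ref{lem:circuits}, w.h.p.\ $\rho_\circ(M')^\alpha\ge e^{-\eps}\kappa(\mu-\eps,1-b-\eps)\,n^\mu L$, for any small $b,\eps>0$. Also $\rho_\circ(M')\le(1+n^{-C_2})\rho_\circ(M)$. This proves the first claim. The second follows by comparison with Theorem \ref{thm:values}.
\end{proof}

For $\mu=1$, $\alpha>2$ and centered $x$, the spectral radius is of order $\sqrt n$ by \cite{BCG}, while $\rho_\circ$ is of the smaller order $(n\log n)^{1/\alpha}$. So for dense matrices, the heaviest cycle governs the spectral radius when $\alpha<2$ and does not when $\alpha>2$. For singular values, the corresponding threshold for the largest entry is $\alpha=4$ \cite{ABP,AT}.

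\begin{thebibliography}{99}

\bibitem{ABP} A. Auffinger, G. Ben Arous and S. P\'ech\'e, \emph{Poisson convergence for the largest eigenvalues of heavy tailed random matrices}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{45} (2009), 589--610.

\bibitem{AT} A. Auffinger and S. Tang, \emph{Extreme eigenvalues of sparse, heavy tailed random matrices}, Stochastic Process. Appl. \textbf{126} (2016), 3310--3330.

\bibitem{BY} Z. D. Bai and Y. Q. Yin, \emph{Limiting behavior of the norm of products of random matrices and two problems of Geman--Hwang}, Probab. Theory Related Fields \textbf{73} (1986), 555--569.

\bibitem{BZ} A. Basak and O. Zeitouni, \emph{Outliers of random perturbations of Toeplitz matrices with finite symbols}, Probab. Theory Related Fields \textbf{178} (2020), 771--826.

\bibitem{BBK} F. Benaych-Georges, C. Bordenave and A. Knowles, \emph{Spectral radii of sparse random matrices}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{56} (2020), 2141--2161.

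\bibitem{BP} F. Benaych-Georges and S. P\'ech\'e, \emph{Localization and delocalization for heavy tailed band matrices}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{50} (2014), 1385--1403.

\bibitem{BCC} C. Bordenave, P. Caputo and D. Chafa\"\i, \emph{Spectrum of non-Hermitian heavy tailed random matrices}, Comm. Math. Phys. \textbf{307} (2011), 513--560.

\bibitem{BCCT} C. Bordenave, P. Caputo, D. Chafa\"\i\ and K. Tikhomirov, \emph{On the spectral radius of a random matrix: an upper bound without fourth moment}, Ann. Probab. \textbf{46} (2018), 2268--2286.

\bibitem{BCG} C. Bordenave, D. Chafa\"\i\ and D. Garc\'\i a-Zelada, \emph{Convergence of the spectral radius of a random matrix through its characteristic polynomial}, Probab. Theory Related Fields \textbf{182} (2022), 1163--1181.

\bibitem{BDMM} \'E. Brunet, B. Derrida, A. H. Mueller and S. Munier, \emph{Effect of selection on ancestry: an exactly soluble case and its phenomenological generalization}, Phys. Rev. E \textbf{76} (2007), 041104.

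\bibitem{But} P. Butkovi\v c, \emph{Max-linear Systems: Theory and Algorithms}, Springer, 2010.

\bibitem{CN} J. E. Cohen and C. M. Newman, \emph{The stability of large random matrices and their products}, Ann. Probab. \textbf{12} (1984), 283--310.

\bibitem{Cos} S. Coste, \emph{Sparse matrices: convergence of the characteristic polynomial seen from infinity}, Electron. J. Probab. \textbf{28} (2023).

\bibitem{DSW} J. Ding, N. Sun and D. B. Wilson, \emph{Supercritical minimum mean-weight cycles}, preprint (2015).

\bibitem{Ess} C. G. Esseen, \emph{On the Kolmogorov--Rogozin inequality for the concentration function}, Z. Wahrsch. Verw. Gebiete \textbf{5} (1966), 210--216.

\bibitem{Gem} S. Geman, \emph{The spectral radius of large random matrices}, Ann. Probab. \textbf{14} (1986), 1318--1328.

\bibitem{GT} F. G\"otze and A. Tikhomirov, \emph{The circular law for random matrices}, Ann. Probab. \textbf{38} (2010), 1444--1491.

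\bibitem{Mah} K. Mahler, \emph{On some inequalities for polynomials in several variables}, J. London Math. Soc. \textbf{37} (1962), 341--344.

\bibitem{MW} C. Mathieu and D. B. Wilson, \emph{The min mean-weight cycle in a random network}, Combin. Probab. Comput. \textbf{22} (2013), 763--782.

\bibitem{RV} M. Rudelson and R. Vershynin, \emph{The Littlewood--Offord problem and invertibility of random matrices}, Adv. Math. \textbf{218} (2008), 600--633.

\bibitem{Sos} A. Soshnikov, \emph{Poisson statistics for the largest eigenvalues of Wigner random matrices with heavy tails}, Electron. Commun. Probab. \textbf{9} (2004), 82--91.

\bibitem{TV} T. Tao and V. Vu, \emph{Random matrices: the circular law}, Commun. Contemp. Math. \textbf{10} (2008), 261--307.

\end{thebibliography}

\end{document}
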